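\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\V}{\mathcal V}
\newcommand{\N}{\mathcal N}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fe}{\mathfrak e}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[Shock profiles for relativistic Landau]{Shock profiles of arbitrary strength for the relativistic Landau equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every admissible shock wave of a relativistic J\"uttner gas, whatever its strength, is resolved by a steady weak solution of the relativistic Landau equation with Coulomb interactions. More precisely, two distinct J\"uttner states satisfying the Rankine--Hugoniot relations are joined by a shock profile if and only if the upstream state is supersonic. We first prove entropy dissipation estimates whose constants depend only on the conserved fluxes. We then deduce a moment estimate which keeps the energy flux from escaping to infinite momenta. Finally we construct the profile by a degree argument for an entropic discretization.
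\end{abstract}

\setcounter{tocdepth}{1}
\maketitle
\tableofcontents

\section{Introduction to the shock profile problem}

For the Euler equations a shock wave is a surface of discontinuity. Kinetic theory predicts that it is really a thin layer in which the gas is out of equilibrium. For the Boltzmann and Landau equations such layers have been constructed only for weak shocks, by perturbing a constant state. In this paper we construct them for shocks of any strength, for the relativistic Landau equation of Belyaev and Budker \cite{BB}.

All physical constants are set to one. A particle of momentum $p\in\R^3$ has energy $p^0=\sqrt{1+|p|^2}$ and velocity $v=p/p^0$. A star denotes evaluation at a second momentum $q$, so $f_*=f(q)$ and $v_*=q/q^0$. After a Lorentz transformation a plane shock is at rest and normal to the flow, and its profile $f(x,p)\ge0$ should solve
\begin{equation}\label{eq}
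v_1\partial_xf=\C(f,f)\quad (x\in\R),\qquad f(x,\cdot)\to M_\pm\quad\text{as }x\to\pm\infty .
\end{equation}
The collision operator is
\[
\C(f,f)=\nabla_p\cdot\int_{\R^3}\Phi(p,q)\,\{f_*\nabla f-f\,(\nabla f)_*\}\,dq,\qquad \Phi=\Lambda S,
\]
where, with $g=p^0q^0-p\cdot q\ge1$ and $s=\sqrt{g^2-1}$,
\[
\Lambda=\frac{g^2}{p^0q^0s^3},\qquad S=s^2I-p\otimes p-q\otimes q+g\,(p\otimes q+q\otimes p).
\]
The end states $M_\pm$ are J\"uttner states moving along the $x$ axis,
\begin{equation}\label{juttner}
M(p)=\frac{\varrho}{4\pi TK_2(1/T)}\exp\Big(-\frac{\gamma\,(p^0-\upsilon p_1)}{T}\Big),\qquad \gamma=(1-\upsilon^2)^{-1/2}.
\end{equation}
Here $\varrho>0$, $T>0$, $|\upsilon|<1$, and the $K_i$ are the modified Bessel functions.

Formally, the fluxes of particles, momentum and energy
\begin{equation}\label{flux}
\fm=\int v_1f\,dp,\qquad \fp=\int v_1p_1f\,dp,\qquad \fe=\int p_1f\,dp
\end{equation}
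do not depend on $x$. For the state \eqref{juttner} they are \cite{Sy,CK}
\begin{equation}\label{fluxM}
\fm=\varrho\gamma\upsilon,\qquad \fp=\varrho h\gamma^2\upsilon^2+\varrho T,\qquad \fe=\varrho h\gamma^2\upsilon,\qquad h(T)=\frac{K_3(1/T)}{K_2(1/T)}.
\end{equation}
Equality of the fluxes of $M_-$ and $M_+$ is the Rankine--Hugoniot condition for the relativistic Euler equations. The speed of sound $c_s(T)$ is given by
\[
c_s^2=\frac{c_p\,T}{c_v\,h},\qquad c_p=\frac{dh}{dT},\qquad c_v=c_p-1 .
\]
We call $M$ \emph{supersonic} if $\upsilon>c_s(T)$ and \emph{subsonic} if $0<\upsilon<c_s(T)$.

\subsection{Notation}
Let $f=f(p)\ge0$ with $\sqrt f\in H^1(\R^3)$. We set $X=\nabla f/f$ on $\{f>0\}$ and $X=0$ elsewhere. The entropy dissipation, the weak form of the collision operator and the entropy flux are
\begin{align*}
D(f)&=\frac12\iint ff_*\,\Phi(X-X_*)\cdot(X-X_*)\,dq\,dp,\\
Q(f,\varphi)&=-\frac12\iint ff_*\,\Phi(X-X_*)\cdot(\nabla\varphi-\nabla\varphi_*)\,dq\,dp,\\
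H(f)&=\int v_1\,\eta(f)\,dp,\qquad \eta(f)=f\log f-f .
\end{align*}
For such $f$ the operator $\C(f,f)$ is a distribution in $p$, and its value on $\varphi\in C_c^\infty$ is $Q(f,\varphi)$. When $f$ is understood we write $\av a=\int af\,dp$ and
\[
n=\av1,\qquad \nu=\av{1/p^0},\qquad W=\av{|v|^2},\qquad W_2=\av{v_2^2},\qquad \D=D/\nu .
\]
A function of $p$ is \emph{axisymmetric} if it depends only on $p_1$ and $p_2^2+p_3^2$. We write $A\lesssim B$ for $A\le CB$, and $A\approx B$ for $A\lesssim B\lesssim A$. Constants may depend on the state $M_-$.

\subsection{Main results}
We first say in which sense \eqref{eq} is solved.

\begin{definition}\label{def}
Let $M_-$ and $M_+$ be distinct J\"uttner states with the same fluxes $(\fm,\fp,\fe)$, where $\fm>0$. A measurable function $f\ge0$ on $\R\times\R^3$ is a shock profile from $M_-$ to $M_+$ if the following hold.
\begin{enumerate}[(i)]
\item For almost every $x$, the function $f(x)=f(x,\cdot)$ satisfies $\sqrt{f(x)}\in H^1(\R^3)$ and $\int p^0f(x)\,dp<\infty$, and its fluxes are $(\fm,\fp,\fe)$.
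\item For every $\varphi\in C_c^\infty(\R^3)$ the function $x\mapsto Q(f(x),\varphi)$ is locally integrable, and
\[
\frac d{dx}\int v_1\varphi f\,dp=Q(f,\varphi)\qquad\text{in the sense of distributions on }\R .
\]
\item For almost every $x_1<x_2$,
\[
H(M_+)\le H(f(x_2))\le H(f(x_1))-\int_{x_1}^{x_2}D(f)\,dx,\qquad H(f(x_1))\le H(M_-).
\]
\item $\displaystyle\lim_{x\to\pm\infty}\int_x^{x+1}\|f(x')-M_\pm\|_{L^1(\R^3)}\,dx'=0$.
\end{enumerate}
\end{definition}

This is a true weak solution, with no renormalization and no defect measure. By (ii) the moments $\int v_1\varphi f\,dp$ are absolutely continuous in $x$, so a profile contains no residual discontinuity. Our main theorem has no restriction on the strength of the shock or on the temperature.

\begin{theorem}\label{main}
Let $M_-$ be any supersonic J\"uttner state, and let $M_+$ be the unique other J\"uttner state with the same fluxes. Then $H(M_+)<H(M_-)$, and there exists a shock profile $f$ from $M_-$ to $M_+$. It is axisymmetric in $p$ and satisfies
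\begin{equation}\label{extra}
\operatorname*{ess\,sup}_{x\in\R}\int p_1^2f\,dp+\sup_{x\in\R}\int_x^{x+1}\!\!\int p^0f\,dp\,dx'<\infty .
\end{equation}
For every $\varphi\in C_c^\infty(\R^3)$, the continuous function $x\mapsto\int v_1\varphi f\,dp$ tends to $\int v_1\varphi M_\pm\,dp$ as $x\to\pm\infty$.
\end{theorem}

The existence and uniqueness of $M_+$ are recalled in Lemma \ref{RH}. As a consequence, the Landau equation selects exactly the admissible shocks.

\begin{theorem}\label{iff}
Let $M_-$ and $M_+$ be distinct J\"uttner states with the same fluxes and with $\fm>0$. A shock profile from $M_-$ to $M_+$ exists if and only if $M_-$ is supersonic.
\end{theorem}

We do not prove that the profile is smooth, unique or stable. We also do not treat the non-relativistic equation.

\subsection{The literature}
We begin with the relativistic Landau equation. Lemou \cite{Le} analyzed the linearized operator, and Strain and Guo \cite{SG} constructed global solutions near equilibrium. Strain and Taskovi\'c \cite{ST} proved an entropy dissipation estimate and obtained spatially homogeneous weak solutions for large data. Their decomposition of the kernel is our starting point. Conditional uniqueness is proved in \cite{SW}. For the inhomogeneous equation, conditional regularity and lower bounds are proved in \cite{HSTT1,HSTT2}. Ouyang, Wu and Xiao \cite{OWX} justified the fluid limit for smooth Euler flows, which excludes shocks. The jump relations for this gas go back to Synge \cite{Sy} and Israel \cite{Is}.

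For the Navier--Stokes equations, profiles of every strength were found by Gilbarg \cite{Gi}. For the Boltzmann equation, Caflisch and Nicolaenko \cite{CN} constructed profiles for weak shocks. Liu and Yu \cite{LY} proved their positivity, and M\'etivier and Zumbrun \cite{MZ} gave sharp bounds. See \cite{CKK} for a recent application to the fluid limit. Albritton, Bedrossian and Novack \cite{ABN} constructed weak shock profiles for the classical Landau--Coulomb equation. All of these kinetic results are perturbative.

Strong profiles are known for simplified models, such as the Broadwell model \cite{Ca} and the scalar Perthame--Tadmor model \cite{Go}. On the other hand, hyperbolic moment closures, including the relativistic Israel--Stewart theory, have no continuous profiles beyond a critical Mach number \cite{BR,OH}. To our knowledge, Theorem \ref{main} is the first existence result for shock profiles of arbitrary strength for a Boltzmann or Landau collision operator. We know of no earlier profiles for the relativistic Landau equation, even for weak shocks.

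\subsection{Overview of the proofs}
A steady solution comes with very little information. The three fluxes are constant and $\int D\,dx$ is bounded. Only the momentum flux has a sign, and it controls neither the mass, nor the energy, nor the entropy at a given point. In particular the hypotheses of the dissipation estimate in \cite{ST} are not available. Two things could go wrong. The gas could collapse into a cold dense sheet, or a vanishing number of fast particles could carry off part of the energy flux.

We exclude both by estimates that use only the fluxes and axisymmetry. They come from testing the dissipation against products $a(p)b(q)$, in the spirit of Desvillettes and Villani \cite{DV}, Desvillettes \cite{De} and \cite{ST}. The key step is the Povzner-type inequality of Proposition \ref{povzner}. It says that friction on fast particles dominates their heating, up to an error that is linear in $D$. The friction does not decay at large momenta and velocities are bounded. We can therefore localize this inequality with a weight whose threshold recedes slowly with the distance. As in the work of Arkeryd and Nouri \cite{AN} on the Boltzmann equation in a slab, distance is measured by an optical depth, here $dy=\nu\,dx$.

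Approximate profiles are obtained from upwind differences in $y$ and a Galerkin ansatz for $\log f$, as in Levermore's closures \cite{Lev}. This scheme is exactly conservative and entropic. We leave the incoming J\"uttner states free, and prescribe instead the three fluxes and the value of the entropy flux at the center. The entropy flux is then trapped between two values of one function $\Psi$ of the boundary data. A supersonic state is a nondegenerate local maximum of $\Psi$, and this is enough to compute a Brouwer degree. Degree arguments for viscous profiles appear in Mock \cite{Mo}.

\subsection{Outline of the remainder of this article}
Section \ref{sec2} collects facts about the kernel and the J\"uttner states. Section \ref{sec3} contains the entropy dissipation estimates, and Section \ref{sec4} the moment estimate. In Section \ref{sec5} we solve the discrete problem, pass to the limit, and prove Theorems \ref{main} and \ref{iff}.

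\section{Structure of the kernel and of the J\"uttner states}\label{sec2}

\subsection{Estimates on the kernel}
We use the following identities, which can be checked directly. The first three are in \cite[Sections 2.4 and 3]{ST}, and the last is from \cite{SG}:
\begin{gather}
S\xi\cdot\xi=|(q^0p-p^0q)\times\xi|^2-((p\times q)\cdot\xi)^2,\qquad s^2=|q^0p-p^0q|^2-|p\times q|^2,\label{id1}\\
(g-1)(p^0q^0+p\cdot q+1)=|p-q|^2+|p\times q|^2,\qquad \partial_{q_j}\Phi^{ij}=2\Lambda\,(gp_i-q_i).\label{id2}
\end{gather}

\begin{lemma}\label{kernel}
For $p\ne q$ we have $\Phi(v-v_*)=0$ and
\begin{gather}
\tfrac12|(v-v_*)\times\xi|^2\le\Phi\xi\cdot\xi\le\frac{4g}s|\xi|^2,\label{k1}\\
q^0\le2gp^0,\qquad |p-q|^2\le s^2p^0q^0,\qquad |v-v_*|\le s/p^0.\label{k2}
\end{gather}
If $\ell=p^0+\beta p_1$, then $\Phi\nabla\ell=\Phi(\nabla\ell)_*$ and
\begin{equation}\label{k3}
(\nabla_p-\nabla_q)\cdot(\Phi\nabla\ell)=-2\Lambda(g+1)(\ell-\ell_*).
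\end{equation}
\end{lemma}

\begin{proof}
Let $z=v-v_*$ and $Z=z\times\xi$. Then \eqref{id1} reads
\[
S\xi\cdot\xi=(p^0q^0)^2\big(|Z|^2-(v_*\cdot Z)^2\big),\qquad s^2=(p^0q^0)^2\big(|z|^2-|z\times v_*|^2\big).
\]
This gives $Sz=0$ and $s\ge p^0|z|$. Since $Z\perp z$, we have $|v_*\cdot Z|\,|z|\le|Z|\,|z\times v_*|$, and so $S\xi\cdot\xi\ge s^2|Z|^2/|z|^2$. The lower bound in \eqref{k1} follows because $\Lambda s^2\ge g/(p^0q^0)=1-v\cdot v_*\ge|z|^2/2$.

Next, $|p\cdot q|+1\le p^0q^0$. Thus $s^2$ and, by \eqref{id2}, $|p-q|^2+|p\times q|^2$ are both at most $2(g-1)p^0q^0$. Hence $S\le4(g-1)p^0q^0I$, which gives the upper bound in \eqref{k1}. The bound on $|p-q|$ follows from $2(g-1)\le s^2$. Also $g\ge q^0(p^0-|p|)\ge q^0/(2p^0)$.

Finally $\nabla\ell-(\nabla\ell)_*=z$. By \eqref{id2}, $\nabla_q\cdot(\Phi\nabla\ell)=2\Lambda(gp-q)\cdot\nabla\ell=2\Lambda(g\ell-\ell_*)$. Exchanging $p$ and $q$ and subtracting gives \eqref{k3}.
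\end{proof}

In particular $|\Phi|\lesssim|v-v_*|^{-1}$. If $\varphi\in C_c^\infty$ is supported in a ball $B$, then $\nabla\varphi$ is a Lipschitz function of $v$. Therefore, with constants depending only on $B$ and $\|\varphi\|_{C^2}$,
\begin{equation}\label{k4}
|\Phi|\,|\nabla\varphi-\nabla\varphi_*|\lesssim1,\qquad |\Phi|\,|\nabla\varphi-\nabla\varphi_*|^2\lesssim(|v|+|v_*|)\big(\one_B(p)+\one_B(q)\big).
\end{equation}

\subsection{The Rankine--Hugoniot relations}
Let $\V_0=\operatorname{span}(1,p^0,p_1)$. The states \eqref{juttner} are the functions $e^U$ with $U$ in the open convex set
\[
\V_0^+=\{\alpha-\beta_0p^0-\beta_1p_1:\ \beta_0>|\beta_1|\}.
\]
The next lemma is classical in substance \cite{Sy,Is}. We include a proof since we need it at all temperatures.

\begin{lemma}\label{RH}
If two distinct J\"uttner states have the same fluxes and $\fm>0$, then one is supersonic and the other is subsonic. If $M$ is supersonic, then exactly one other J\"uttner state has the same fluxes. Moreover, in this case
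\begin{equation}\label{notcold}
\fe^2>\fm^2+\fp^2,
\end{equation}
and the quadratic form $\phi\mapsto\int v_1\phi^2M\,dp$ is positive definite on $\V_0$.
\end{lemma}

\begin{proof}
The Bessel recurrences give $h>4T$ and $T^2c_p=1+5hT-h^2$. Differentiating the last identity,
\[
Tc_p'=3c_p+(5-2c_p)\,h/T .
\]
As $T\to0$ we have $h\to1$ and $c_p\to5/2$. Wherever $c_p<5/2$ we have $Tc_p'\ge20-5c_p>0$. Hence $c_p\ge5/2$ for all $T$, and therefore $Tc_p'\le3c_p$ and $c_s^2<5/12$. It follows that
\[
T\,\frac{1-c_s^2}{c_s^2}\,\frac d{dT}\log\frac{h^2}{1-c_s^2}
=2c_v+1-\frac{3c_pT}h-\frac{Tc_p'}{c_pc_v}\ge\frac{5c_v+1}4-\frac3{c_v}>0 .
\]
So $h^2/(1-c_s^2)$ increases strictly, starting from the value $1$.

Fix $\fm>0$ and $a=\fe/\fm=h\gamma$. By \eqref{fluxM}, the states with these two values are parametrized by $T\in(0,T_a)$, where $h(T_a)=a$. Along this family
\[
b(T)=\frac\fp\fm=h\gamma\upsilon+\frac T{\gamma\upsilon},\qquad b'(T)=\frac{c_v}{\gamma\upsilon}\Big(\frac{c_s^2}{\upsilon^2}-1\Big).
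\]
A state is supersonic exactly when $h^2/(1-c_s^2)<a^2$, that is, on an interval $(0,T_*)$ with $T_*<T_a$. On this interval $b$ decreases strictly from $b(0+)=\sqrt{a^2-1}$. On $(T_*,T_a)$ the states are subsonic and $b$ increases strictly to $+\infty$. This proves the first two claims and \eqref{notcold}.

The quadratic form is the differential of the map from $U\in\V_0^+$ to the fluxes of $e^U$. In the coordinates $(\fm,a,T)$ we see that it is nondegenerate whenever $b'\ne0$. A Lorentz boost preserves $\V_0$ and $dp/p^0$. It turns the form into $\gamma\int(v_1+\upsilon)\phi^2M_0\,dp$, where $M_0$ is the state at rest with the same $\varrho$ and $T$. The last integral is positive definite for $\upsilon=1$ and nondegenerate for $c_s<\upsilon<1$. So it is positive definite in this whole range.
\end{proof}

From now on $M_-=e^{U_-}$ is a fixed supersonic state with fluxes $(\fm,\fp,\fe)$, and $M_+$ is its subsonic partner.

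\section{Entropy dissipation estimates}\label{sec3}

We call $f=f(p)\ge0$ \emph{admissible} if it is axisymmetric, $\sqrt f\in H^1(\R^3)$, and
\begin{equation}\label{adm}
\av{v_1p_1}\le2\fp,\qquad \av{|v_1|}\ge\fm .
\end{equation}
Since $v_1^2=v_1p_1/p^0$, an admissible function satisfies
\begin{equation}\label{adm2}
\av{v_1^2}\le2\fp,\qquad \av{|v_1|}^2\le2\fp\,\nu,\qquad n\ge\nu\gtrsim1 .
\end{equation}
Most of this section rests on the following inequality.

\begin{lemma}\label{test}
Let $f$ be admissible. Let $a,b\in L^2(f\,dp)$ be smooth with bounded gradients, with $a$ even and $b$ odd in $p_2$. Then
\begin{equation}\label{star}
\big|\av{\partial_1a}\av{v_2b}-\av{v_1a}\av{\partial_2b}+\av a\av{v_1\partial_2b-v_2\partial_1b}\big|\le2\sqrt{D\,\av{a^2}\av{b^2}}.
\end{equation}
\end{lemma}

\begin{proof}
Let $z=v-v_*$ and $Z=z\times(X-X_*)$. By \eqref{k1},
\begin{equation}\label{DZ}
\iint ff_*|Z|^2\,dq\,dp\le4D .
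\end{equation}
We have $ff_*Z_3=\mathcal X(ff_*)$, where $\mathcal X=z_1(\partial_{p_2}-\partial_{q_2})-z_2(\partial_{p_1}-\partial_{q_1})$. This vector field is divergence free because $\partial_2v_1=\partial_1v_2$. Integrating by parts and using \eqref{DZ}, we bound $|\iint ff_*\,\mathcal X(ab_*)|$ by the right side of \eqref{star}. Now expand $\mathcal X(ab_*)$. The terms which are odd in $p_2$ integrate to zero, and the others give the left side.
\end{proof}

We will often take $b=v_2$. For this choice $v_1\partial_2b-v_2\partial_1b=v_1/p^0$, and axisymmetry gives $\av{\partial_2b}=\av{(1-v_2^2)/p^0}\in[\nu/2,\nu]$. For $r\ge1$ we set
\[
Y_r=\big\langle v\cdot p\,(p^0+r)^{-3/2}\big\rangle .
\]

\begin{proposition}\label{diss}
Every admissible $f$ satisfies
\begin{gather}
W\lesssim1+D/\nu^2,\qquad n+\nu W\lesssim\nu+D,\label{E1}\\
Y_r\lesssim r^{-3/2}+\sqrt{D/n}\qquad(r\ge1).\label{E2}
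\end{gather}
If in addition
\begin{equation}\label{halo}
\av{|v_1||v|^2}\ge c_0>0,
\end{equation}
then, with a constant depending also on $c_0$,
\begin{equation}\label{E3}
\nu\lesssim1+\D .
\end{equation}
\end{proposition}

\begin{proof}
Let $\nu'=\av{\partial_1v_1}=\av{(1-v_1^2)/p^0}$. We first check that $\nu'\gtrsim\nu$. Split $\av{|v_1|}$ over the sets $\{v_1^2\le\frac12\}$, $\{v_1^2>\frac12,\ p^0\le L\}$ and $\{v_1^2>\frac12,\ p^0>L\}$. Using $1-v_1^2\ge(p^0)^{-2}$ on the second set, we get
\[
\fm\le2\sqrt{\fp\nu'}+L^3\nu'+3\fp/L .
\]
Taking $L$ large gives $\nu'\gtrsim1$. Since $\nu\le\nu'+2\fp$, we get $\nu'\gtrsim\nu$.

Now \eqref{star} with $a=v_1$ and $b=v_2$, together with \eqref{adm2}, gives $\nu W_2\lesssim\nu+\sqrt{DW_2}$. As $W=2W_2+\av{v_1^2}$, this is the first bound in \eqref{E1}. The second follows from $n\le\nu+W$ and $\nu\gtrsim1$.

For \eqref{E2} take $a=1$ and $b=p_1p_2\phi$, where $\phi=(p^0+r)^{-3/2}$. Then
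\[
v_1\partial_2b-v_2\partial_1b=(v_1p_1-v_2p_2)\phi,\qquad |\partial_2b|\le3|p_1|\phi,\qquad \av{b^2}\le\av{v_1p_1}.
\]
We have $Y_r=\av{v_1p_1\phi}+2\av{v_2p_2\phi}$ and $\av{v_1p_1\phi}\lesssim r^{-3/2}$. Also $|\av{v_1}|/n\lesssim\nu^{-1/2}$, and
\[
\av{|p_1|\phi}^2\le\av{v_1p_1\phi}\av{p^0\phi}\lesssim r^{-3/2}\big(Y_r+\nu r^{-3/2}\big).
\]
Dividing \eqref{star} by $n$, we get $Y_r\lesssim r^{-3/2}+r^{-3/4}\sqrt{Y_r}+\sqrt{D/n}$. This implies \eqref{E2}.

For \eqref{E3} it suffices to show $\nu^2\lesssim1+D$. We may assume $D\le\nu^2$, and then $W\lesssim1$. Take $a=v_1|v|^2$ and $b=v_2$. Since $|a|+|\partial_1a|\lesssim|v|^2$, \eqref{star} gives $\nu\av{v_1^2|v|^2}\lesssim1+\sqrt\nu+\sqrt D$. By \eqref{halo}, $c_0^2\le W\av{v_1^2|v|^2}$. Hence $\nu\lesssim1+\sqrt D$.
\end{proof}

The next lemma will provide compactness in $p$.

\begin{lemma}\label{fisher}
Let $f$ be admissible and $\bar v=\av{v_1}/n$. Then
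\begin{gather}
\nu\av{(v_1-\bar v)^2}\lesssim\nu W_2+\sqrt{DnW_2},\label{E4}\\
W_2^2\int|\nabla\sqrt f|^2\,dp\lesssim W_2D+n\nu^2.\label{E5}
\end{gather}
If $D(f)=0$, then $f$ is a J\"uttner state \eqref{juttner}.
\end{lemma}

\begin{proof}
Estimate \eqref{E4} is \eqref{star} with $a=v_1-\bar v$ and $b=v_2$. Next multiply $Z_3$ by $v_{*2}f_*$ and integrate in $q$. For almost every $p$ with $f(p)>0$ we obtain
\[
W_2X_1=\int Z_3\,v_{*2}f_*\,dq-\int f_*\,(z_1\partial_{q_2}-z_2\partial_{q_1})v_{*2}\,dq .
\]
The last term is an affine function of $v$ with coefficients of size $O(\nu)$. Multiplying $Z_1$ by $v_{*3}f_*$ or by $v_{*2}f_*$ gives formulas of the same kind for $W_2X_2$ and $W_2X_3$. Now \eqref{E5} follows from the Cauchy--Schwarz inequality and \eqref{DZ}.

If $D=0$, these formulas give $\nabla f=f\,(Av+\mu)$ with a constant matrix $A$ and a constant vector $\mu$. So $f$ is smooth and, being nonzero, positive. Then $Z=z\times Az$ vanishes identically, which forces $A$ to be scalar. Thus $\log f$ is an affine function of $(p^0,p)$. Axisymmetry and integrability give $\log f\in\V_0^+$.
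\end{proof}

\section{A moment estimate for the collision operator}\label{sec4}

We need a second moment estimate, with weights truncated at both ends. For $r,R\ge1$ let
\[
w(t)=w_{r,R}(t)=\min(t,R)\,\min(1,t/r)^3,\qquad \E_{r,R}(f)=\int_{p^0\ge2}w(p^0)f\,dp .
\]
The function $w$ is nondecreasing, $w(t)\le\min(t,t^4r^{-3})$, and $w(\lambda t)\le\lambda^4w(t)$ for $\lambda\ge1$.

Fix smooth nondecreasing functions $\sigma$ and $\chi_0$ on $[0,\infty)$. We require $\sigma(t)=t$ on $[0,\frac12]$ and $\sigma=1$ on $[1,\infty)$, while $\chi_0=0$ on $[0,12]$ and $\chi_0=1$ on $[24,\infty)$. Define
\[
\theta(t)=\chi_0(t)\,\sigma(t/r)^3\,R\,\sigma(t/R),\qquad \varphi_{r,R}(t)=\int_0^t\theta(t')\,dt' .
\]
Then $\theta=R$ for large $t$, and uniformly in $r$ and $R$,
\begin{equation}\label{theta}
\theta\lesssim w,\qquad \theta\approx w\ \text{ for }t\ge24,\qquad 0\le\theta'\lesssim w/t,\qquad |\partial_r\varphi_{r,R}|\lesssim w\,\one_{t\ge12}.
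\end{equation}
The last bound holds because $|\partial_r\theta|\lesssim r^{-1}w\,\one_{12\le t\le r}$.

\begin{proposition}\label{povzner}
There are constants $c_1,C>0$ and an integer $R_0$ with the following property. Let $f$ be admissible, smooth and exponentially decaying with its gradient. Let $r\ge1$, $R\ge R_0$, and $\ell=p^0+\beta p_1$ with $|\beta|\le\frac12$. Then
\begin{equation}\label{pov}
\frac1\nu\,Q\big(f,\varphi_{r,R}(\ell)\big)\le-c_1\,\E_{r,R}(f)+C\big(\D(f)+r^{-3}\big).
\end{equation}
\end{proposition}

\begin{proof}
We write $\E=\E_{r,R}(f)$, $w=w(p^0)$, $\theta=\theta(\ell)$ and $\theta_*=\theta(\ell_*)$. Note that $p^0/2\le\ell\le3p^0/2$. Define the friction term
\[
\F=\iint_{g\ge2}ff_*\,\frac{(\ell-\ell_*)(\theta-\theta_*)}{p^0q^0}\,dq\,dp,
\]
whose integrand is nonnegative. We will prove that, for every $\eps\in(0,1)$,
\begin{align}
Q\big(f,\varphi_{r,R}(\ell)\big)&\le D-\F+Cn\int_{p^0\ge2}\frac w{p^0}f\,dp,\label{s1}\\
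n\int_{p^0\ge2}\frac w{p^0}f\,dp&\le2\eps\,\nu\E+C_\eps\big(D+\nu r^{-3}\big),\label{s2}\\
\nu\E&\lesssim\F+D+\nu r^{-3}.\label{s3}
\end{align}
These give \eqref{pov} when $\eps$ is small.

\emph{Step 1: proof of \eqref{s1}.} By Lemma \ref{kernel},
\[
Q\big(f,\varphi_{r,R}(\ell)\big)=-\frac12\iint(\theta-\theta_*)\,\Phi\nabla\ell\cdot(\nabla_p-\nabla_q)(ff_*)\,dq\,dp .
\]
Let $0\le\chi\le1$ be a smooth function of $s(p^0+q^0)$, equal to $1$ when this quantity is at most $1$ and to $0$ when it is at least $2$. Then $g\le2$ on the support of $\chi$. The vectors $(\nabla_p-\nabla_q)g$ and $(\nabla_p-\nabla_q)(p^0+q^0)$ are parallel to $v-v_*$, so $\Phi(\nabla_p-\nabla_q)\chi=0$.

Insert $1=\chi+(1-\chi)$ in the integral. In the first part use the Cauchy--Schwarz inequality. In the second integrate by parts, and use \eqref{k3} and $\Lambda(g+1)\ge1/(p^0q^0)$. This gives
\[
Q\big(f,\varphi_{r,R}(\ell)\big)\le D-\F+C\iint ff_*\,|\Phi|\,\big\{\chi\,(\theta-\theta_*)^2+(1-\chi)\,\theta'(\ell)\big\}\,dq\,dp .
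\]
On $\{g\ge2\}$ we have $|\Phi|\lesssim1$, so this region contributes at most the last term of \eqref{s1}.

On $\{g\le2\}$, Lemma \ref{kernel} gives $p^0/4\le q^0\le4p^0$, $|\Phi|\lesssim1/s$ and $|\ell-\ell_*|\lesssim sp^0$. Thus $|\theta-\theta_*|\lesssim sw$, and the expression in braces vanishes unless $p^0\ge2$. Where $\chi\ne0$ we have $s\lesssim1/p^0$, so $|\Phi|(\theta-\theta_*)^2\lesssim sw^2\lesssim w$. Where $\chi\ne1$ we have $s\gtrsim1/p^0$, so $|\Phi|\theta'(\ell)\lesssim w$. It remains to show that
\begin{equation}\label{azimuth}
\int_{\{q:\,g\le2\}}f_*\,dq\lesssim n/p^0 .
\end{equation}
We may assume $p^0\ge8$, so that $q^0\ge2$ and $|v_*|^2\ge3/4$ on this set. By \eqref{adm}, the part where $|v_{*1}|\ge1/2$ has mass $\lesssim1/p^0\lesssim n/p^0$. On the remaining part, rotations about the axis move $v_*$ along a circle of radius at least $1/2$. By \eqref{k2}, the condition $g\le2$ holds only on a fraction $\lesssim1/p^0$ of this circle. Since $f$ is axisymmetric, \eqref{azimuth} follows.

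\emph{Step 2: proof of \eqref{s2}.} Write the left side as $\iint_{p^0\ge2}ff_*\,w/p^0$. The region $q^0\le\eps p^0$ contributes at most $\eps\nu\E$. In the region $\eps p^0<q^0<2$ we have $w\le C_\eps r^{-3}$. So it contributes at most $C_\eps r^{-3}\nu W$, which is controlled by \eqref{E1}.

In the remaining region $q^0\ge2$ and $w\le\eps^{-4}w(q^0)$. Moreover $\sqrt w/p^0\lesssim v\cdot p\,(p^0+r)^{-3/2}$ for $p^0\ge2$. Since $\nu\gtrsim1$, this region contributes at most
\[
C_\eps Y_r\int_{q^0\ge2}\sqrt{w(q^0)}\,f_*\,dq\le C_\eps Y_r\sqrt{n\E}\le\eps\nu\E+C_\eps\,nY_r^2 .
\]
By \eqref{E2} and \eqref{E1}, $nY_r^2\lesssim D+nr^{-3}\lesssim D+\nu r^{-3}$.

\emph{Step 3: proof of \eqref{s3}.} Let $A\ge48$ and $\rho_0\ge2$ be large constants, chosen below, and take $R_0\ge A\rho_0$. Let $\rho$ be the smallest number in $[\rho_0,\infty)$ such that
\[
\int_{q^0\le\rho}\frac{f_*}{q^0}\,dq\ge\frac\nu2 .
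\]
If $\rho>\rho_0$, then equality holds, and \eqref{E2} gives
\[
\frac\nu2=\int_{q^0\ge\rho}\frac{f_*}{q^0}\,dq\lesssim\rho^{-1/2}Y_\rho\lesssim\rho^{-2}+\sqrt{\frac D{n\rho}} .
\]
Since $\nu\gtrsim1$, a large choice of $\rho_0$ yields
\begin{equation}\label{median}
\rho\,n\,\nu\lesssim D\qquad\text{whenever }\rho>\rho_0 .
\end{equation}

If $A\rho>R$, then $\rho>\rho_0$ and $w\le A\rho$ everywhere, so \eqref{s3} follows from \eqref{median}. Suppose now that $A\rho\le R$. Then $w(A\rho)\ge Aw(\rho)$. Let $q^0\le\rho$ and $p^0\ge A\rho$. If $A$ is large, then \eqref{k2} and \eqref{theta} give $g\ge2$, $\ell-\ell_*\ge p^0/4$ and $\theta-\theta_*\gtrsim w$. Therefore
\[
\F\gtrsim\nu\int_{p^0\ge A\rho}wf\,dp .
\]
It remains to bound $\nu\int_{2\le p^0\le A\rho}wf\,dp$. If $\rho>\rho_0$, it is $\lesssim D$ by \eqref{median}. If $\rho=\rho_0$, it is $\lesssim r^{-3}\nu W\lesssim D+\nu r^{-3}$ by \eqref{E1}.
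\end{proof}

\section{Existence of a shock profile}\label{sec5}

\subsection{Existence for a discretized problem}
For $U\in\V_0^+$ define
\[
\Psi(U)=\int v_1UM_-\,dp-\int v_1e^U\,dp .
\]
By Lemma \ref{RH}, $U_-$ is a critical point of $\Psi$ with negative definite Hessian, and $\Psi(U_-)=H(M_-)$. Fix a closed ball $\Omega\subset\V_0^+$ centered at $U_-$ on which $U_-$ is the only maximum point of $\Psi$. Fix a number $\kappa\ne H(M_+)$ with
\[
\max_{\partial\Omega}\Psi<\kappa<\Psi(U_-).
\]
The state with exponent $U_1=\alpha-p^0-p_1/2$ moves to the left, so $\Psi(U_1)>\Psi(U_-)$ for large $\alpha$. Fix such a $U_1$ and let $\Gamma(t)=(1-t)U_-+tU_1$ for $0\le t\le1$.

Let $\V=\V_0\oplus\V_1$, where $\V_1$ is a finite dimensional space of axisymmetric $C_c^\infty$ functions. Put $\V^+=\V_0^++\V_1$. Let $\delta>0$ and $N\ge1$. The unknowns are $f_k=e^{u_k}$, with
\[
u_k\in\V^+\ \text{ for }|k|\le N,\qquad u_{-N-1}\in\Omega,\qquad u_{N+1}=\Gamma(t).
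\]
Write $v^\pm=\max(\pm v_1,0)$. For $-N-1\le k\le N$, define at the interface between the cells $k$ and $k+1$
\begin{gather*}
F_k=f_k\one_{p_1>0}+f_{k+1}\one_{p_1<0},\qquad J_k(\varphi)=\int v_1\varphi F_k\,dp,\qquad H_k=H(F_k),\\
\N_k=\int\big(v^+\eta(f_k|f_{k+1})+v^-\eta(f_{k+1}|f_k)\big)\,dp .
\end{gather*}
Here $\eta(a|b)=a\log(a/b)-a+b\ge(\sqrt a-\sqrt b)^2$. The scheme is
\begin{align}
J_k(\varphi)-J_{k-1}(\varphi)&=\frac\delta{\nu(f_k)}\,Q(f_k,\varphi)&&(\varphi\in\V,\ |k|\le N),\label{sch1}\\
J_{-N-1}(\phi)&=\int v_1\phi M_-\,dp&&(\phi\in\V_0).\label{sch2}
\end{align}
For fixed $t$ this is a smooth finite dimensional system with as many equations as unknowns. Since $Q(f,\phi)=0$ for $\phi\in\V_0$, every $F_k$ has the fluxes $(\fm,\fp,\fe)$.

We take $\varphi=u_k$ in \eqref{sch1} and use $u_k(f_k-a)=\eta(f_k)-\eta(a)+\eta(a|f_k)$. This gives
\begin{equation}\label{ent1}
H_{k-1}-H_k=\delta\,\D(f_k)+\int\big(v^+\eta(f_{k-1}|f_k)+v^-\eta(f_{k+1}|f_k)\big)\,dp .
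\end{equation}
At the two ends, the same identity and the values of the fluxes give
\begin{align*}
H_{-N-1}&=\Psi(u_{-N-1})-\int v^-\eta(f_{-N}|f_{-N-1})\,dp,\\
H_N&=\Psi(u_{N+1})+\int v^+\eta(f_N|f_{N+1})\,dp .
\end{align*}
Consequently $H_k$ is nonincreasing in $k$, and
\begin{gather}
\Psi(u_{N+1})\le H_k\le\Psi(u_{-N-1}),\label{ent2}\\
\sum_{|k|\le N}\delta\,\D(f_k)+\sum_{k=-N-1}^N\N_k=\Psi(u_{-N-1})-\Psi(u_{N+1})\le C.\label{ent3}
\end{gather}
The constant $C$ does not depend on $\V$, $\delta$ or $N$.

\begin{proposition}\label{degree}
For all $\V$, $\delta$ and $N$ there are $t\in[0,1]$ and a solution of \eqref{sch1}--\eqref{sch2} with $u_{-N-1}\in\Omega$ and $H_0=\kappa$.
\end{proposition}

\begin{proof}
\emph{Step 1: the solutions with $u_{-N-1}\in\Omega$ and $t\in[0,1]$ form a compact set.} In this step bounds may depend on $\V$ and $N$. Let $B$ be a ball centered at the origin that contains the supports of $\V_1$ in its interior, and let $B^\pm=B\cap\{\pm p_1>0\}$. We have $\eta(f_k|f_{k+1})\ge f_k(|u_{k+1}-u_k|-1)$. So if $u_k$ is bounded on $B^+$, then \eqref{ent3} bounds $\int_{B^+}v^+|u_{k+1}|\,dp$. Since $\V$ is finite dimensional, $u_{k+1}$ is then bounded on $B^+$.

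By induction from the left end, all the $u_k$ are bounded on $B^+$. By induction from the right end, they are bounded on $B^-$. Hence they are bounded in $\V$. The same two inductions, using $\eta(a|b)\ge(\sqrt a-\sqrt b)^2$, bound $\int|v_1|f_k\,dp$. This integral is infinite when $u_k\in\V\setminus\V^+$. By Fatou's lemma, limits of solutions therefore remain in $\V^+$.

\emph{Step 2: the end points.} For $t=1$ there is no solution, by \eqref{ent2} and $\Psi(U_1)>\max_\Omega\Psi$. For $t=0$, \eqref{ent3} forces all the $\N_k$ to vanish. So the only solution is $u_k\equiv U_-$, and it has $H_0>\kappa$.

This solution is nondegenerate. Indeed, let $(\omega_k)$ solve the linearized system, with $\omega_{-N-1}\in\V_0$ and $\omega_{N+1}=0$. Test the $k$th equation with $\omega_k$, test the linearization of \eqref{sch2} with $\omega_{-N-1}$, and add. The collision terms are nonpositive, and we obtain
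\[
\frac12\int v_1\omega_{-N-1}^2M_-\,dp+\frac12\sum_{k=-N-1}^N\int|v_1|(\omega_{k+1}-\omega_k)^2M_-\,dp\le0 .
\]
By Lemma \ref{RH}, all the $\omega_k$ vanish.

\emph{Step 3: conclusion.} Suppose that no solution with $u_{-N-1}\in\Omega$ has $H_0=\kappa$. Let $\mathcal O$ be the relatively open set of unknowns and parameters $t\in[0,1]$ for which $u_{-N-1}$ is interior to $\Omega$ and $H_0>\kappa$. By \eqref{ent2}, a solution with $u_{-N-1}\in\partial\Omega$ has $H_0<\kappa$. So the solutions in $\mathcal O$ are exactly those with $u_{-N-1}\in\Omega$ and $H_0\ge\kappa$. By Step 1 they form a compact set.

By the general homotopy invariance of the Brouwer degree \cite[Chapter 1]{Dei}, the degree of the system on the slice $\mathcal O_t$ is independent of $t$. By Step 2 it is $\pm1$ at $t=0$ and $0$ at $t=1$. This is a contradiction.
\end{proof}

\subsection{Uniform estimates}
Let $\mathcal T$ be a sequence of axisymmetric $C_c^\infty$ functions which, for each ball centered at the origin, contains a $C^2$-dense subset of those supported in that ball. Let $\eps\in(0,1)$ be a small constant, fixed below and depending only on $M_-$.

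For a large integer $j$ we take $\delta=1/j$ and $N=j^2$. We choose $\V$ to contain the first $j$ elements of $\mathcal T$ and the finitely many functions $\varphi_{r,R}(p^0+\beta p_1)$ with
\[
r\in1+\eps\delta\{0,\dots,2N+2\},\qquad R\in\{R_0,\dots,j\},\qquad \beta\in\{0,\tfrac12\}.
\]
This is possible because each of them differs from an element of $\V_0$ by a function in $C_c^\infty$. We fix a solution given by Proposition \ref{degree}. The values of the fluxes of $F_{k-1}$ and $F_k$ show that $f_k$ is admissible for $|k|\le N$.

Define
\[
E_j(f)=\int_{p^0\ge2}\min(p^0,j)f\,dp,\qquad \tau_R=p^0-\frac1R\varphi_{1,R}(p^0).
\]
The function $\tau_R$ is bounded, $1\le\tau_R\le p^0$, and $\tau_R=p^0$ for $p^0\le12$. Also $\tau_R\to p^0$ pointwise as $R\to\infty$.

\begin{proposition}\label{uniform}
There are constants $C,c_0>0$ such that the following holds for all large $j$. Each $F=F_k$ satisfies
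\begin{equation}\label{U1}
\begin{gathered}
\int v_1F\,dp=\fm,\qquad \int v_1p_1F\,dp=\fp,\qquad \int v_1p_1\min(p^0,j)F\,dp\le C,\\
\Big|\int v_1\tau_RF\,dp-\fe\Big|\le\frac CR\quad\text{for all integers }R_0\le R\le j .
\end{gathered}
\end{equation}
Each $f_k$ with $|k|\le N$ satisfies \eqref{halo}. Finally, for every $|m|\le N$,
\begin{equation}\label{U2}
\sum_{|k|\le N,\ |k-m|\le j}\delta\,E_j(f_k)\le C .
\end{equation}
\end{proposition}

\begin{proof}
Fix an interface $m$, and fix $R$ and $\beta$ as above. Let
\[
r_k=1+\eps\delta\operatorname{dist}(k,\{m,m+1\}),\qquad \varphi_k=\varphi_{r_k,R}(p^0+\beta p_1),
\]
and set $I_k=\int(v^+f_k\varphi_{k+1}-v^-f_{k+1}\varphi_k)\,dp$. By \eqref{sch1},
\[
I_k-I_{k-1}=\frac{\delta\,Q(f_k,\varphi_k)}{\nu(f_k)}+\int f_k\big(v^+(\varphi_{k+1}-\varphi_k)+v^-(\varphi_{k-1}-\varphi_k)\big)\,dp .
\]
By \eqref{theta}, the last integral is at most $C\eps\delta\,\E_{r_k,R}(f_k)$. We fix $\eps$ so that $C\eps\le c_1/2$. Proposition \ref{povzner} then gives
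\[
I_k-I_{k-1}+\frac{c_1}2\,\delta\,\E_{r_k,R}(f_k)\le C\delta\big(\D(f_k)+r_k^{-3}\big).
\]
The sum of the right sides is bounded, by \eqref{ent3}. The boundary states lie in a compact set of J\"uttner states, and $0\le\varphi_k\lesssim(p^0)^2$. Hence $I_{-N-1}\le C$ and $I_N\ge-C$. We sum over $k\le m$ and over $k>m$ separately. Since $r_m=r_{m+1}=1$, we get
\begin{equation}\label{key}
\big|J_m\big(\varphi_{1,R}(p^0+\beta p_1)\big)\big|+\sum_{|k|\le N}\delta\,\E_{r_k,R}(f_k)\le C .
\end{equation}

With $R=j$, this gives \eqref{U2}. With $\beta=0$, it gives the last bound in \eqref{U1}. The difference $\varphi_{1,j}(p^0+p_1/2)-\varphi_{1,j}(p^0)$ has the sign of $p_1$, and its size is $\gtrsim|p_1|\min(p^0,j)$ when $p^0\ge48$. Comparing \eqref{key} for $\beta=\frac12$ and $\beta=0$ therefore gives the third bound in \eqref{U1}.

By \eqref{notcold} we have $\fe>\fm$. Fix $R$ so large that $C/R\le(\fe-\fm)/2$. Then
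\[
\frac{\fe-\fm}2\le J_k(\tau_R-1)\le\int v^+(\tau_R-1)f_k\,dp .
\]
Since $0\le\tau_R-1\lesssim|v|^2$, this proves \eqref{halo}.
\end{proof}

\subsection{Compactness}
In the next two lemmas the value $j=\infty$ is allowed, and $c_0$ and the constant in \eqref{U1} are those of Proposition \ref{uniform}.

\begin{lemma}\label{equi}
Let $f$ be admissible and satisfy \eqref{halo}. Let $G\ge1+\D(f)+E_j(f)$. Then, for $\varphi\in C_c^\infty$,
\[
\nu\lesssim G,\qquad W\lesssim G^{2/3}+\frac Gj,\qquad \frac{|Q(f,\varphi)|}\nu\le C_\varphi\Big(G^{5/6}+\frac G{\sqrt j}\Big),
\]
where $C_\varphi$ depends only on $\|\varphi\|_{C^2}$ and on a ball $B$ containing the support of $\varphi$.
\end{lemma}

\begin{proof}
The first bound is \eqref{E3}. Splitting at $p^0=L\ge2$, we have $W\lesssim\sqrt L\,Y_1+E_j/\min(L,j)$. By \eqref{E2}, $Y_1\lesssim\sqrt G$. The choice $L=2G^{1/3}$ gives the second bound.

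Next, $\av{|v|}\le W+\sqrt{\nu W}$ and $\av{\one_B|v|}\lesssim\min(\nu,\sqrt{\nu W})$. Using \eqref{k4}, the Cauchy--Schwarz inequality and $n\le\nu+W$, we get
\[
Q(f,\varphi)^2\lesssim D\big(n\av{\one_B|v|}+\av{\one_B}\av{|v|}\big)\lesssim D\,\nu\big(W+\sqrt{\nu W}\big).
\]
By \eqref{E1}, $\nu W\lesssim\nu+\D\lesssim G$. The third bound follows.
\end{proof}

\begin{lemma}\label{compact}
Let $f_i$ and $\tilde f_i$ be admissible functions satisfying \eqref{halo}. Suppose that $F^i=f_i\one_{p_1>0}+\tilde f_i\one_{p_1<0}$ satisfies \eqref{U1} with $j=j_i\to\infty$. Suppose also that $\D$ and $E_{j_i}$ are bounded along both sequences, and that
\[
\int|v_1|\Big(\sqrt{f_i}-\sqrt{\tilde f_i}\Big)^2dp\to0 .
\]
Then, along a subsequence, $f_i$ and $\tilde f_i$ converge in $L^1$ to an admissible function $f$. This function has fluxes $(\fm,\fp,\fe)$, and it satisfies \eqref{halo} and \eqref{U1} with $j=\infty$. Moreover
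\begin{gather*}
\nu(f_i)\to\nu(f),\qquad H(F^i)\to H(f),\qquad Q(f_i,\varphi)\to Q(f,\varphi)\quad(\varphi\in C_c^\infty),\\
\D(f)\le\liminf\D(f_i),\qquad E_\infty(f)\le\liminf E_{j_i}(f_i).
\end{gather*}
\end{lemma}

\begin{proof}
By \eqref{E3} and \eqref{E1}, the quantities $\nu$, $D$ and $n$ are bounded along both sequences. The bound on $E_{j_i}$ makes both sequences tight. So along a subsequence $f_i$ converges narrowly to a measure $\mu$ of finite energy. Since $\int|v_1||f_i-\tilde f_i|\,dp\to0$, we also have $v_1F^i\to v_1\mu$ narrowly. The bounds \eqref{U1} pass to the limit, the third one giving tightness for the momentum flux. Letting $R\to\infty$ afterwards, we see that $\mu$ has the fluxes $(\fm,\fp,\fe)$.

We claim that $\int v_2^2\,d\mu>0$. Otherwise $\mu$ lives on the axis, and \eqref{E4} shows that $v_1$ is constant $\mu$-almost everywhere. Then $\mu$ is a point mass, at a point $p$ of the axis. This gives $\fp=\fm p_1$ and $\fe=\fm p^0$, contradicting \eqref{notcold}.

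By the claim and \eqref{E5}, $\sqrt{f_i}$ is bounded in $H^1$. By Rellich's theorem and tightness, a subsequence of $f_i$ converges in $L^1$ to a function $f$, with $\nabla\sqrt{f_i}\rightharpoonup\nabla\sqrt f$ in $L^2$. The sequence is bounded in $L^3$, so it also converges in $L^2$. The same argument applies to $\tilde f_i$, and the limit is the same.

By symmetry, $Q(f_i,\varphi)=-\iint(f_i)_*\nabla f_i\cdot\Phi(\nabla\varphi-\nabla\varphi_*)$. The kernel here is bounded by \eqref{k4}, and $\nabla f_i\rightharpoonup\nabla f$ weakly in $L^1$. So $Q$ converges. Next, $D(f_i)$ is a nonnegative quadratic functional of $(\nabla_p-\nabla_q)\sqrt{f_i(f_i)_*}$, which converges weakly in $L^2(\R^6)$. So $D$ is lower semicontinuous. The bound on $E_\infty$ is Fatou's lemma.

Finally we use the elementary bound $|\eta(F)|\lesssim F^2+F(1+\log p^0)+(p^0)^{-4}$. By the Cauchy--Schwarz inequality,
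\[
\int_{p^0>L}|v_1|(1+\log p^0)F^i\,dp\lesssim\sup_{t>L}\frac{1+\log t}{\sqrt t},
\]
uniformly in $i$. Vitali's theorem now gives $H(F^i)\to H(f)$.
\end{proof}

\subsection{Passage to the limit}

\begin{proof}[Proof of Theorem \ref{main}]
We regard the $j$th discrete solution as a step function of $y\in(-j,j)$. For $k\delta\le y<(k+1)\delta$ we set $f^j(y)=f_k$, $\tilde f^j(y)=f_{k+1}$, $F^j(y)=F_k$ and
\[
G_j(y)=1+\D(f_k)+\D(f_{k+1})+E_j(f_k)+E_j(f_{k+1})+j\,\N_k .
\]
By \eqref{ent3} and \eqref{U2}, the integral of $G_j$ over any unit interval is bounded by a fixed constant.

\emph{Step 1: convergence.} Let $\varphi\in\mathcal T$ and $J^j(y,\varphi)=\int v_1\varphi F^j(y)\,dp$. For large $j$, \eqref{sch1} and Lemma \ref{equi} give
\[
|J^j(y',\varphi)-J^j(y,\varphi)|\le C_\varphi\big((|y'-y|+\delta)^{1/6}+j^{-1/2}\big)\qquad(|y'-y|\le1).
\]
Moreover $G_j\le C$ at some point of $[0,1]$, and $J^j$ is bounded there by \eqref{E1} and \eqref{E3}. Along a subsequence, $J^j(\cdot,\varphi)$ therefore converges locally uniformly to a function $J(\cdot,\varphi)$, for every $\varphi\in\mathcal T$. Each limit is uniformly H\"older continuous on $\R$.

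By Fatou's lemma, $\liminf G_j(y)<\infty$ for almost every $y$. Fix such a $y$. Lemma \ref{compact} applies to any subsequence along which $G_j(y)$ is bounded. Each resulting limit $f$ is axisymmetric and satisfies $\int v_1\varphi f\,dp=J(y,\varphi)$ for all $\varphi\in\mathcal T$. These relations determine it, and we denote it by $f(y)$. They also show that $y\mapsto f(y)\in L^1$ is measurable.

It follows that, for every $L$,
\[
\one_{\{G_j(y)\le L\}}\,\|f^j(y)-f(y)\|_{L^1}\to0\qquad\text{for almost every }y .
\]
The set $\{G_j>L\}$ has measure at most $C/L$ in each unit interval. Hence $f^j\to f$ locally in measure. In the same way, $H(F^j)$ and $Q(f^j,\varphi)/\nu(f^j)$ converge locally in measure to the corresponding quantities for $f$. The latter are locally uniformly integrable by Lemma \ref{equi}. Passing to the limit in \eqref{sch1}, we obtain
\begin{equation}\label{yeq}
\frac d{dy}\int v_1\varphi f(y)\,dp=\frac{Q(f(y),\varphi)}{\nu(f(y))}\qquad(\varphi\in\mathcal T).
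\end{equation}

By Lemma \ref{compact} and Fatou's lemma, $G=1+\D(f)+E_\infty(f)$ has uniformly bounded integrals over unit intervals. Lemma \ref{equi} with $j=\infty$ then extends \eqref{yeq} to all axisymmetric $\varphi\in C_c^\infty$. Averaging over rotations about the axis extends it to all $\varphi\in C_c^\infty$.

\emph{Step 2: the entropy inequality.} Pass to a subsequence for which $H(F^j(y))\to H(f(y))$ almost everywhere. For each $\lambda>0$, Lemma \ref{compact} gives
\[
\D(f(y))\le\liminf_j\big(\D(f^j(y))+\lambda G_j(y)\big).
\]
We apply Fatou's lemma and \eqref{ent1}, and then let $\lambda\to0$. For almost every $y_1<y_2$ we get
\begin{equation}\label{yent}
H(f(y_2))+\int_{y_1}^{y_2}\D(f)\,dy\le H(f(y_1)).
\end{equation}
By \eqref{ent2}, $H(f(y))$ is bounded, so $\D(f)\in L^1(\R)$. Since $H_0=\kappa$, we have $H(f(y))\ge\kappa$ for $y<0$ and $H(f(y))\le\kappa$ for $y>0$.

\emph{Step 3: the end states.} We discard a null set of $y$. Let $y_i\to+\infty$ be any sequence with $\D(f(y_i))\to0$ and $G(y_i)$ bounded. Such sequences exist. Apply Lemma \ref{compact} with $f_i=\tilde f_i=f(y_i)$. By Lemma \ref{fisher}, every limit is a J\"uttner state. It has the fluxes of $M_-$, and its entropy flux is at most $\kappa<H(M_-)$. By Lemma \ref{RH} it is $M_+$. Thus $f(y_i)\to M_+$ in $L^1$, $H(f(y_i))\to H(M_+)$, and $H(M_+)\le\kappa$.

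Since $\kappa\ne H(M_+)$, we have $H(M_+)<\kappa<H(M_-)$. The same argument as $y_i\to-\infty$ produces limits with entropy flux at least $\kappa$. These limits must be $M_-$. In particular $H(f(y))$ decreases from $H(M_-)$ to $H(M_+)$.

As $y\to\pm\infty$, the translates $\D(f(y+\cdot))$ tend to zero in $L^1(0,1)$, while $G(y+\cdot)$ stays bounded in $L^1(0,1)$. By what we just proved, $\|f(y+\cdot)-M_\pm\|_{L^1}\to0$ in measure on $(0,1)$. Also $\|f-M_\pm\|_{L^1}/\nu(f)\lesssim1+W\lesssim G^{2/3}$, which is uniformly integrable. Therefore
\begin{equation}\label{yend}
\int_y^{y+1}\frac{\|f(y')-M_\pm\|_{L^1}}{\nu(f(y'))}\,dy'\to0\qquad\text{as }y\to\pm\infty .
\end{equation}
The moments $\int v_1\varphi f(y)\,dp$ are uniformly continuous in $y$, by \eqref{yeq} and Lemma \ref{equi}. So they converge pointwise to those of $M_\pm$.

\emph{Step 4: return to the variable $x$.} Define
\[
x(y)=\int_0^y\frac{dy'}{\nu(f(y'))}.
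\]
Since $1\lesssim\nu\lesssim G$, this function is Lipschitz with an almost everywhere positive derivative. By Jensen's inequality, $x(y+1)-x(y)\gtrsim1$. So it is a bijection of $\R$ with an absolutely continuous inverse, and $dy=\nu\,dx$. Unit intervals in $x$ correspond to intervals of bounded length in $y$.

We now regard $f$ as a function of $x$. Property (i) of Definition \ref{def} is contained in Lemma \ref{compact}. Properties (ii), (iii) and (iv) follow from \eqref{yeq}, \eqref{yent} and \eqref{yend}. The first bound in \eqref{extra} is \eqref{U1} with $j=\infty$. The second follows from $\int p^0f\,dp\le E_\infty(f)+4\nu\lesssim G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{iff}]
By Lemma \ref{RH}, exactly one of the two states is supersonic. If it is $M_-$, a profile exists by Theorem \ref{main}. If it is $M_+$, then Theorem \ref{main}, applied with the states exchanged, gives $H(M_-)<H(M_+)$. This is incompatible with Definition \ref{def}(iii).
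\end{proof}

\end{document}
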